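\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}

\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fA}{{\mathsf A}}
\newcommand{\fF}{{\mathsf F}}
\newcommand{\fS}{{\mathsf S}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\numberwithin{equation}{section}

\begin{document}

\title{Topological full groups and $\cZ$-stability}
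\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the C$^*$-simple topological full groups and dynamical alternating groups of Kerr and Tucker-Drob have $\cZ$-stable reduced C$^*$-algebras whenever the acting group has polynomial growth. This answers a question of Kerr and Petrakos and gives uncountably many finitely generated simple groups with $\cZ$-stable reduced C$^*$-algebra. The main step is the equivariant $\cZ$-stability of Bernoulli shifts over Schreier graphs of polynomial growth, with no amenability assumption on the group. The central sequences come from a tournament among the tensor factors.
\end{abstract}

\maketitle

\section{Introduction}

A II$_1$ factor is McDuff as soon as it has two central sequences that fail to commute. The C$^*$-algebraic counterpart of this property is tensorial absorption of the Jiang--Su algebra $\cZ$. For simple unital finite C$^*$-algebras it implies stable rank one and strict comparison with respect to quasitraces \cite{Ror04}. It is much harder to verify than the McDuff property, since commutators must be small in norm and one cannot discard a part of the algebra because it has small trace. In the nuclear setting the work of Matui and Sato \cite{MatSat12} shows how to use strict comparison to absorb such a remainder. There is no principle of this kind for simple reduced group C$^*$-algebras, which are nonnuclear: they can have strict comparison and a McDuff tracial closure without being $\cZ$-stable (Remark~\ref{R-example}).

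Much is known about the weaker regularity properties of these algebras. Stable rank one for free groups goes back to Dykema, Haagerup, and R{\o}rdam \cite{DykHaaRor97}. Strict comparison has been established for free groups, acylindrically hyperbolic groups with trivial finite radical, and many others \cite{AGKP25,Oza25} by way of Robert's notion of selflessness \cite{Rob25}. The groups known to have a simple $\cZ$-stable reduced C$^*$-algebra are far fewer. They include the infinite direct sum of copies of $F_\infty$ \cite{BolPra26} and the infinite braid group \cite{Oml26}, where every finite set commutes exactly with a large subgroup. Recently Bruce and Geffen added Thompson's group $F$ to the list \cite{BruGef26}. There a finite set of group elements permutes a long string of commuting copies of $\cZ$ by translations, and one can invoke the equivariant $\cZ$-stability of the Bernoulli shift of $\Zb$. Amenability is essential to that step, as the shift of a countable group $G$ on $\cZ^{\otimes G}$ is equivariantly $\cZ$-stable only if $G$ is amenable \cite{GarLup21}.

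Topological full groups provide a natural test of what can be done without it. For an action $\Gamma\curvearrowright X$ on the Cantor set, write $\fF(\Gamma,X)$ for the topological full group and $\fA(\Gamma,X)$ for Nekrashevych's dynamical alternating group \cite{Nek19}. When $\Gamma$ is amenable and the action is minimal and topologically free, the von Neumann algebras of these groups have property Gamma \cite{KerTuc23} and are in fact McDuff \cite{KerPet25}. Building on an example of Elek and Monod \cite{EleMon13}, Kerr and Tucker-Drob constructed subshifts for which the groups are C$^*$-simple \cite{KerTuc23}. Kerr and Petrakos isolated a feature of these subshifts, the presence of a \emph{specification ridge}, and used it to prove stable rank one \cite{KerPet26}. They left open whether any of the resulting C$^*$-algebras is $\cZ$-stable. We show that all of them are when $\Gamma$ has polynomial growth. For a group $G$ of homeomorphisms and an open set $U$ we write $G_U$ for the \emph{rigid stabilizer}, i.e., the subgroup of elements that act trivially off $U$.

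\begin{theoremi}\label{T-full}
Let $\Gamma$ be a countable group whose finitely generated subgroups have polynomial growth, and let $\Gamma\curvearrowright X$ be a minimal action on the Cantor set. Suppose that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item the action is a subshift on at least four symbols with a specification ridge, or more generally $\fA(\Gamma,X)_U$ contains $F_2$ for every nonempty open $U\subseteq X$;
\item $\Gamma$ is finitely generated, the action is free, and $\fF(\Gamma,X)_U$ is nonamenable for every nonempty open $U\subseteq X$.
\end{enumerate}
Then $C^*_\lambda(G)$ is $\cZ$-stable for every group $G$ with $\fA(\Gamma,X)\subseteq G\subseteq\fF(\Gamma,X)$.
\end{theoremi}

These C$^*$-algebras are simple by \cite{LeBMat18}. Already for $\Gamma=\Zb^2$ the construction in \cite{KerTuc23} produces uncountably many pairwise nonisomorphic finitely generated simple groups to which the theorem applies. To our knowledge they are the first finitely generated simple groups shown to have a $\cZ$-stable reduced C$^*$-algebra.

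Theorem~\ref{T-full} is derived from a general criterion. We fix a free ultrafilter $\omega$ on $\Nb$ and write $A_\omega$ for the norm ultrapower of a C$^*$-algebra $A$.

\begin{theoremi}\label{T-homeo}
Let $G$ be a countable group of homeomorphisms of a nonempty Hausdorff space $X$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item for every finite set $\Omega\subseteq G$ there is a $d\in\Nb$ such that $\{x\in X : |\Omega^Lx|\leq L^d\}$ has nonempty interior for infinitely many $L\in\Nb$, and
\item for every nonempty open $U\subseteq X$ there is a unital embedding $\cZ\to C^*_\lambda(G_U)_\omega$, as is the case when $G_U$ contains $F_2$.
\end{enumerate}
Then $C^*_\lambda(G)$ is $\cZ$-stable.
\end{theoremi}

Behind both statements is a fact about Bernoulli shifts, in which the acting group need not be amenable.

\begin{theoremi}\label{T-Bernoulli}
Let $G$ be a finitely generated group acting transitively on an infinite set $I$ whose Schreier graph has polynomial growth. Let $B$ be a unital separable C$^*$-algebra containing a unital copy of $\cZ$. Then $\cZ$ embeds unitally into the $G$-fixed part of the central sequence algebra of $B^{\otimes I}$. In particular the full and reduced crossed products of $G\curvearrowright B^{\otimes I}$ are $\cZ$-stable, and so is $C^*_\lambda(H\wr_I G)$ for every countable group $H$ containing $F_2$.
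\end{theoremi}

As in \cite{KerTuc23,KerPet25,KerPet26}, we start from a thin tower whose levels carry commuting subalgebras, which a given finite set $\Omega\subseteq G$ permutes away from the boundary of the tower. We call the levels \emph{sites} and give them weights which decrease linearly from $1$ to $0$ over a ball of radius $L$. Of the permutations coming from $\Omega$ we retain only the fact that they change each weight by at most $1/L$. We therefore look for elements of the tensor product that are built from the weights in a symmetric way and depend on them with a Lipschitz constant much smaller than $L$.

Each site holds a label, i.e., a basis vector for a large matrix algebra, together with a private copy of $\cZ$. From the labels and weights we define a tournament with at most one winner. The copy of $\cZ$ belonging to the winner is approximately invariant. Because the outcome must depend continuously on the weights, there will be ties, and then there is no winner. For the McDuff property one could afford to ignore these configurations, but in norm one cannot. The main point is that ties can be resolved by changing one label at a time, in such a way that each change can be read off from the configuration it produces. This allows us to superpose all of the admissible changes in a single operator without having to choose among them, and it follows that the winner's copy of $\cZ$ is full in the algebra of approximately invariant sequences. Each round of the tournament multiplies the Lipschitz constant by $36$, regardless of the number $k$ of players in a match. With $N$ sites there are about $\log_k N$ rounds, and so for large $k$ the Lipschitz constant is an arbitrarily small power of $N$. This is where polynomial growth enters. The tournament is reminiscent of the one used by Peterson and Fischer for mutual exclusion \cite{PetFis77}.

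It remains to pass from a full cone over $\cZ$ to a unital copy of $\cZ$. This is a special case of a problem of Dadarlat--Toms \cite{DadTom09} and Kirchberg--R{\o}rdam \cite{KirRor15} whose solution appears in the recent preprint \cite{Ope26}. We include a short direct proof of the case that we need.

The stable rank theorem of \cite{KerPet26} requires no growth condition on the amenable group $\Gamma$. We do not know whether Theorem~\ref{T-full} holds in that generality. Nor do we know whether the nonamenability of $\fA(\Gamma,X)$, which suffices for C$^*$-simplicity \cite{Sca23}, can replace the hypothesis on rigid stabilizers.

Sections~\ref{S-notation} and \ref{S-prelim} fix notation. The tournament is constructed in Section~\ref{S-tournament} with the help of a lemma from Section~\ref{S-moves}. Full cones are treated in Section~\ref{S-cones}, and Section~\ref{S-invariant} puts these ingredients together. Section~\ref{S-rigid} is needed only for case (ii) of Theorem~\ref{T-full}. The three theorems are proved in Section~\ref{S-proofs}.

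\section{Notation and terminology}\label{S-notation}

We write $A\Subset B$ when $A$ is a finite subset of $B$, and $\fS_W$ for the symmetric group of a finite set $W$. For a real number $c$ we put $c_+=\max(c,0)$ and $[c]=\min(c_+,1)$. The maximum of an empty family of nonnegative numbers is $0$. Cubes $[0,1]^W$ carry the supremum metric. The canonical unitaries in $C^*_\lambda(G)$ are written $u_g$.

Tensor products are minimal. For a unital C$^*$-algebra $E$ and sets $J\subseteq I$ we regard $E^{\otimes J}$ as a subalgebra of $E^{\otimes I}$, and $z^{(t)}$ denotes the copy of $z\in E$ at $t\in I$. Permutations of $I$ act on $E^{\otimes I}$ by $\sigma z^{(t)}=z^{(\sigma t)}$.

Order zero maps are always completely positive and contractive. By \cite{WinZac09}, the order zero maps $\psi$ from $E$ to a unital C$^*$-algebra $C$ correspond to the unital homomorphisms into $C$ from
\[
\widetilde{C}E=\{a\in C([0,1],E) : a(0)\in\Cb1\}.
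\]
One can write $\psi=\psi(1)\pi(\cdot)$ for a homomorphism $\pi:E\to C^{**}$ whose range commutes with $\psi(1)$. For continuous $g:[0,1]\to[0,1]$ with $g(0)=0$, the map $g(\psi)=g(\psi(1))\pi(\cdot)$ is again an order zero map into $C$. For a finite set $W$ we put
\[
\cE_W(E)=(\widetilde{C}E)^{\otimes W}=\{a\in C([0,1]^W,E^{\otimes W}) : a(s)\in E^{\otimes\supp s}\text{ for all } s\}.
\]
In this picture $\fS_W$ acts by $(\sigma a)(s)=\sigma(a(\sigma^{-1}s))$.

The dimension drop algebra $Z_{p,q}$ consists of the $a\in C([0,1],M_p\otimes M_q)$ with $a(0)\in M_p\otimes1$ and $a(1)\in1\otimes M_q$. We use the following standard facts.
\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z-basic} The algebra $\cZ$ is simple and nuclear, is isomorphic to $\cZ\otimes\cZ$, and contains a unital copy of $Z_{p,q}$ whenever $p$ and $q$ are coprime \cite{JiaSu99,Ror04}. The two factor embeddings $\cZ\to\cZ\otimes\cZ$ are homotopic through unital homomorphisms \cite[Theorem~2.2]{DadWin09}.

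\item\label{Z-relations} For $n\geq2$, $Z_{n,n+1}$ is the universal unital C$^*$-algebra generated by an order zero map $\varphi$ on $M_n$ and an element $v$ such that $v^*v=1-\varphi(1)$ and $\varphi(e_{11})v=v$ \cite{RorWin10,Sat10}. It is semiprojective \cite{EilLorPed98}.

\item\label{Z-diagonal} The algebra $\cZ$ is a unital inductive limit of algebras of the form $Z_{n,n+1}$ \cite{JacWin14}. By the usual diagonal argument this has two consequences. First, an ultraproduct of unital C$^*$-algebras which receives a unital homomorphism from every $Z_{n,n+1}$ contains $\cZ$ unitally. Second, let $A\subseteq D$ be a unital inclusion of separable C$^*$-algebras and let $T$ be a self-adjoint generating set of $D$. Suppose that for all $n\geq2$, $\cF\Subset Z_{n,n+1}$, $T_0\Subset T$, and $\eps>0$ there is a unital homomorphism $\Phi:Z_{n,n+1}\to A_\omega$ with $\|\Phi(z)a-a\Phi(z)\|<\eps$ for $z\in\cF$ and $a\in T_0$. Then $\cZ$ embeds unitally into $A_\omega\cap D'$.

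\item\label{Z-central} A unital separable C$^*$-algebra $D$ is $\cZ$-stable if and only if $\cZ$ embeds unitally into $D_\omega\cap D'$ \cite[Theorem~2.2]{TomWin07}.

\item\label{Z-free} There is a unital embedding of $\cZ$ into $C^*_\lambda(F_\infty)$, and hence into $C^*_\lambda(F_2)$ \cite[Section~6.3]{Rob12}.
\end{enumerate}

\section{Preliminaries on topological full groups}\label{S-prelim}

Let $\Gamma\curvearrowright X$ be a minimal action of a countable group on the Cantor set. The group $\fF(\Gamma,X)$ consists of the homeomorphisms of $X$ that agree near each point with an element of $\Gamma$. A \emph{clopen tower} is a pair $(S,B)$, with $S\Subset\Gamma$ and $B\subseteq X$ clopen, for which the \emph{levels} $sB$, $s\in S$, are pairwise disjoint. The sets $Sx$ for $x\in B$ are its \emph{columns}. The even permutations of the levels form a finite subgroup $\fA(S,B)$ of $\fF(\Gamma,X)$, and $\fA(\Gamma,X)$ is the group generated by all of these subgroups. A \emph{$3$-cycle} is a generator of a group $\fA(S,B)$ with $|S|=3$.

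We will not need the definition of a specification ridge \cite[Definition~4.1]{KerPet26}. We use only the following consequence: for a subshift on at least four symbols with a specification ridge, $\fA(\Gamma,X)_U$ contains $F_2$ for every nonempty open set $U$ \cite[Remark~4.2 and Lemma~5.1]{KerPet26}.

\section{From moves to operators}\label{S-moves}

Let $\cM$ be a nonempty finite set and put $\lambda=\log(1+|\cM|^{1/2})$. Define maps $h,\Theta:[0,1]^\cM\to\ell^2(\cM)$ by
\[
h(c)_m=\frac{e^{\lambda c_m}-1}{|\cM|^{1/2}},\qquad \Theta(c)=\frac{h(c)}{\max(1,\|h(c)\|_2)} .
\]
This is a variant of the familiar exponential smoothing of a maximum. The map $\Theta$ commutes with permutations of $\cM$ and preserves supports. We have $\|\Theta(c)\|_2\leq1$, with equality if $c_m=1$ for some $m$. Moreover
\begin{equation}\label{E-Theta}
\|\Theta(c)-\Theta(c')\|_2\leq2\lambda\|c-c'\|_\infty .
\end{equation}
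Indeed the derivative of $h(c)_m$ with respect to $c_m$ is $\lambda(h(c)_m+|\cM|^{-1/2})$. So if $c$ moves along a segment at unit speed then $h(c)$ moves at speed at most $\lambda(\|h(c)\|_2+1)$, and the radial retraction onto the unit ball divides this bound by $\max(1,\|h(c)\|_2)$.

\begin{lemma}\label{L-moves}
Let $W$ and $\Xi$ be finite sets, and suppose that each $m\in\cM$ is assigned a partially defined map $x\mapsto mx$ on $\Xi$. Let $c_m(s,x)\in[0,1]$, for $m\in\cM$, $s\in[0,1]^W$, and $x\in\Xi$, be $\ell$-Lipschitz in $s$ and zero when $mx$ is undefined. Suppose that
\begin{equation}\label{E-injective}
\text{for each $s$, the map $(m,x)\mapsto mx$ is injective on $\{(m,x) : c_m(s,x)>0\}$.}
\end{equation}
Define operators on $\ell^2(\Xi)$ by
\[
v(s)\delta_x=\sum_{m\in\cM}\Theta(c(s,x))_m\,\delta_{mx}.
\]
Then $v(s)$ is a contraction, $v(s)^*v(s)$ is diagonal, and its entry at $x$ is $1$ if $c_m(s,x)=1$ for some $m$. The function $v$ is $3\lambda\ell$-Lipschitz.
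\end{lemma}

\begin{proof}
By \eqref{E-injective} the vectors $v(s)\delta_x$ are pairwise orthogonal and have norms $\|\Theta(c(s,x))\|_2$. This gives all but the last assertion. Given $s$ and $s'$, let $Y$ be the set of pairs $(m,x)$ for which $c_m(s,x)>0$ or $c_m(s',x)>0$. Then $v(s)-v(s')$ is the composition of the operator
\[
\delta_x\mapsto\sum_m\big(\Theta(c(s,x))_m-\Theta(c(s',x))_m\big)\delta_{(m,x)}
\]
into $\ell^2(Y)$ with the operator $\delta_{(m,x)}\mapsto\delta_{mx}$. The first has orthogonal columns, and so by \eqref{E-Theta} its norm is at most $2\lambda\ell\|s-s'\|_\infty$. The second comes from a map that is at most two-to-one, and so its norm is at most $\sqrt2$.
\end{proof}

\section{The tournament}\label{S-tournament}

For a finite set $\Lambda$ we write $M_\Lambda$ for the algebra of operators on $\ell^2(\Lambda)$, so that $M_\Lambda^{\otimes W}$ acts on $\ell^2(\Lambda^W)$.

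\begin{lemma}\label{L-tournament}
Let $b\geq2$ be an integer and let $\delta>0$. There is a $K\in\Nb$ such that for every nonempty finite set $W$ there are a set $\Lambda$ whose cardinality is a power of $b$ and contractions $f_t$, $t\in W$, and $v_1,\dots,v_K$ in $\cE_W(M_\Lambda)$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item the $f_t$ are positive, pairwise orthogonal, and take diagonal values, and $f_t(s)=0$ when $s_t=0$;
\item $\sigma f_t=f_{\sigma t}$ and $\sigma v_l=v_l$ for all $\sigma\in\fS_W$, $t\in W$, and $l\leq K$;
\item all of the $f_t$ and $v_l$ are $K|W|^\delta$-Lipschitz;
\item with $f=\sum_tf_t$, one has $\sum_lv_l(s)^*f(s)v_l(s)\geq1$ whenever $\|s\|_\infty\geq1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a power $k$ of $b$ such that $k^{\delta/2}\geq36$. Given $W$, let $D$ be the least integer with $k^D>|W|$, and set $R=2kD$ and
\[
\Lambda=\{1,\dots,k\}^D\times\big((\Zb/b\Zb)^k\big)^D .
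\]
Elements of $W$ will be called \emph{sites}. A \emph{configuration} $x\in\Lambda^W$ gives each site $t$ an \emph{address} $\alpha_t\in\{1,\dots,k\}^D$ and vectors $\beta_{t,1},\dots,\beta_{t,D}\in(\Zb/b\Zb)^k$.

\smallskip
\emph{Step 1: scores.} Fix $s\in[0,1]^W$ and a configuration $x$. For $0\leq j\leq D$, two sites are in the same \emph{$j$-block} if their addresses agree in all coordinates greater than $j$. Thus a $0$-block consists of the sites with a given address, and $W$ is the only $D$-block. Two sites \emph{meet in round $j$} if they are in the same $j$-block but not in the same $(j-1)$-block. Suppose that $t$ and $t'$ meet in round $j$, and name them so that $\alpha_t(j)<\alpha_{t'}(j)$. We say that $t$ \emph{beats} $t'$ if
\[
\beta_{t,j}(\alpha_{t'}(j))=\beta_{t',j}(\alpha_t(j)),
\]
and otherwise that $t'$ beats $t$. Either site can arrange to beat the other by changing one entry of its own vector. For any two sites that meet, put $\kappa(t,t')=1/2$ if $t$ beats $t'$ and $\kappa(t,t')=2$ if not. Define the \emph{scores}
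\begin{align*}
S_0(t)&=12R\big(s_t-\max\{s_{t'} : t'\neq t,\ \alpha_{t'}=\alpha_t\}\big)_+,\\
S_j(t)&=12\big(S_{j-1}(t)-\max\{\kappa(t,t')S_{j-1}(t') : t'\text{ meets $t$ in round $j$}\}\big)_+
\end{align*}
for $1\leq j\leq D$, and put $T_j=\max_tS_j(t)$. We write $S_j(t;x)$ and $T_j(x)$ when the configuration needs to be specified. The scores have the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{I-unique} In each $j$-block there is at most one site $t$ with $S_j(t)>0$.
\item\label{I-local} Given $s$ and the addresses, $S_j(t)$ depends only on the vectors $\beta_{t',i}$ with $i\leq j$ and $t'$ in the $j$-block of $t$.
\item\label{I-support} If $s_t=0$ then all scores of $t$ are zero and no score depends on the label of $t$.
\item\label{I-Lip} Every score is $\ell$-Lipschitz in $s$, where $\ell=24R\cdot36^D$.
\end{enumerate}
Properties \ref{I-local}--\ref{I-Lip} are immediate by induction on $j$, and \ref{I-unique} is clear for $j=0$. Suppose that \ref{I-unique} holds for $j-1$ and that $t\neq t'$ lie in one $j$-block and have positive $j$th scores. Then their $(j-1)$st scores are positive, and so they meet in round $j$. If $t$ beats $t'$, say, we get both $S_{j-1}(t)>S_{j-1}(t')/2$ and $S_{j-1}(t')>2S_{j-1}(t)$, which is absurd. This proves \ref{I-unique}.

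Let $f_t(s)$ be the diagonal operator whose entry at $x$ is $[S_D(t;x)]$. By \ref{I-unique} and \ref{I-support} the $f_t$ belong to $\cE_W(M_\Lambda)$ and satisfy (i), and the entry of $f(s)$ at $x$ is $[T_D(x)]$. Let $P(s)$ be the diagonal projection onto the configurations with $T_0\geq1$. It will only be used for one $s$ at a time.

\smallskip
\emph{Step 2: producing a contestant.} Number the addresses from $1$ to $k^D$, and let $\Pi$ consist of the two partial injections $a\mapsto2a$ and $a\mapsto2a+1$ and their inverses. Any address can be carried to any other by at most $2\log_2k^D\leq R$ applications of members of $\Pi$. Fix $\pi\in\Pi$. For $t\in W$ let $m_t$ be the move that replaces $\alpha_t$ by $\pi\alpha_t$, when this is defined, and give it the weight
\[
c_t(s,x)=\big[\min\big(S_0(t;m_tx)-2,\ 2-T_0(x)\big)\big].
\]
The weight is $0$ when the move is undefined.

We check \eqref{E-injective}. Suppose that $y=m_tx=m_{t'}x'$ with both weights positive. If $t=t'$ then $x=x'$. If $t\neq t'$ then $S_0(t';y)>2>S_0(t';x)$. The configurations $x$ and $y$ differ only in the address of $t$, so the score of $t'$ can have gone up only because $t$ has left the address of $t'$. Thus $\alpha_t=\pi\alpha_{t'}$ in $y$. By symmetry we also have $\alpha_{t'}=\pi\alpha_t$ in $y$. This is impossible, since $\pi$ either raises every number in its domain or lowers every number in its domain. Let $v'_\pi$ be the function supplied by Lemma~\ref{L-moves}. Moves of positive weight lead to configurations with $T_0>2$, and so $Pv'_\pi=v'_\pi$.

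Suppose that $\|s\|_\infty\geq1/4$ and $T_0(x)<1$. Set $H(a)=\max\{s_t : \alpha_t=a\}$. This is at least $1/4$ at some address, and it is $0$ at another because $k^D>|W|$. Hence there are an address $a$ and a $\pi\in\Pi$ with $H(a)-H(\pi a)\geq1/(4R)$. Take a site $t$ with address $a$ and $s_t=H(a)$. For this $\pi$ we have $S_0(t;m_tx)\geq3$, and so $c_t(s,x)=1$. Therefore
\begin{equation}\label{E-first}
P(s)+\sum_{\pi\in\Pi}v'_\pi(s)^*P(s)v'_\pi(s)\geq1\qquad\text{when }\|s\|_\infty\geq1/4 .
\end{equation}

\smallskip
\emph{Step 3: producing a winner.} Fix $\gamma\in(\Zb/b\Zb)^k$. For $t\in W$ and $1\leq j\leq D$ let $m_{t,j}$ be the move that adds $\gamma$ to $\beta_{t,j}$, and give it the weight
\[
c_{t,j}(s,x)=\Big[\min\Big(S_j(t;m_{t,j}x)-5,\ 2-\max_{j\leq i\leq D}T_i(x)\Big)\Big].
\]
We claim that if this weight is positive and $y=m_{t,j}x$ then
\begin{equation}\label{E-wins}
S_i(t;y)>5\quad\text{and}\quad S_i(t';y)<2\qquad\text{for all } t'\neq t\text{ and } j\leq i\leq D .
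\end{equation}
The first inequality holds for $i=j$. Suppose that it holds for some $i\geq j$. The other sites in the $i$-block of $t$ then have $i$th score zero by \ref{I-unique}. For $t'$ outside this block, \ref{I-local} gives $S_i(t';y)=S_i(t';x)<2$. So the second inequality holds for $i$, and if $i<D$ then $S_{i+1}(t;y)>12(5-2\cdot2)>5$. The claim follows by induction.

Now suppose that $y=m_{t,j}x=m_{t',j'}x'$ with both weights positive. Applying \eqref{E-wins} with $i=D$ we get $t=t'$. Suppose that $j<j'$. By \ref{I-local} the configurations $x'$ and $y$ have the same $(j'-1)$st scores. These satisfy \eqref{E-wins}, and so $S_{j'}(t;x')>12(5-2\cdot2)$, no matter who beats whom in round $j'$. This contradicts $T_{j'}(x')<2$. The case $j'<j$ is symmetric, and so $j=j'$ and $x=x'$. Thus \eqref{E-injective} holds. Let $v''_\gamma$ be the function supplied by Lemma~\ref{L-moves}. By \eqref{E-wins} we have $fv''_\gamma=v''_\gamma$.

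Suppose that $T_0(x)\geq1>T_D(x)$. Let $j-1$ be the largest index with $T_{j-1}(x)\geq1$, and take a site $t$ with $S_{j-1}(t;x)=T_{j-1}(x)$. For each $a\neq\alpha_t(j)$, the sites $t'$ that meet $t$ in round $j$ and have $\alpha_{t'}(j)=a$ lie in a single $(j-1)$-block. So at most one of them has a positive $(j-1)$st score, and we can choose $\gamma(a)$ so that $t$ beats this site after the move $m_{t,j}$. Choose $\gamma$ in this way. The move does not alter the $(j-1)$st scores, and so
\[
S_j(t;m_{t,j}x)\geq12\big(T_{j-1}(x)-\tfrac12T_{j-1}(x)\big)\geq6 .
\]
As $T_i(x)<1$ for $i\geq j$, we get $c_{t,j}(s,x)=1$. Therefore
\begin{equation}\label{E-second}
f(s)+\sum_\gamma v''_\gamma(s)^*f(s)v''_\gamma(s)\geq P(s)\qquad\text{for all } s .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} By \ref{I-support}, a move at a site outside $\supp s$ has weight zero, and the weights depend only on the labels over $\supp s$. Hence the $v'_\pi$ and $v''_\gamma$ belong to $\cE_W(M_\Lambda)$. Let the $v_l$ be the $5(b^k+1)$ products $v''v'$ in which $v''$ is $1$ or some $v''_\gamma$ and $v'$ is $1$ or some $v'_\pi$. Then (iv) follows from \eqref{E-first} and \eqref{E-second}. The definitions of the scores and weights use no structure on the set $W$, which gives (ii). Finally, the weights are $\ell$-Lipschitz and each of the two families has at most $D|W|$ moves. Since $D\leq1+\log_k|W|$ and $36^D\leq36|W|^{\delta/2}$, Lemma~\ref{L-moves} bounds all of the Lipschitz constants by $C(1+\log|W|)^2|W|^{\delta/2}$, where $C$ depends only on $k$. This yields (iii) for some $K\geq5(b^k+1)$ depending only on $b$ and $\delta$, and we complete the list of the $v_l$ with zeros.
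\end{proof}

\section{Full cones}\label{S-cones}

\begin{definition}\label{D-cone}
Let $m\in\Nb$. An \emph{$m$-full cone} in a unital C$^*$-algebra $C$ is an order zero map $\psi:\cZ\to C$ for which there exist $x_1,\dots,x_m\in C$ such that $\sum_ax_a^*x_a=1$ and $\psi(1)x_a=x_a$ for all $a$.
\end{definition}

If $\psi:\cZ\to C$ is an order zero map and $\psi(1)$ is full, then $C$ has an $m$-full cone for some $m$. Indeed $(\psi(1)-\eta)_+$ is full for a small $\eta>0$, and we can use $g(\psi)$ where $g(t)=[t/\eta]$.

\begin{lemma}\label{L-join}
Let $\psi$ and $\psi'$ be order zero maps from $\cZ$ into the bounded operators on a Hilbert space, with commuting ranges. Then there is an order zero map $\psi\vee\psi'$ from $\cZ$ into the C$^*$-algebra generated by these ranges such that $(\psi\vee\psi')(1)=\max(\psi(1),\psi'(1))$ and, for every $z\in\cZ$, the operator $(\psi\vee\psi')(z)$ agrees
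\begin{enumerate}[label=(\roman*)]
\item with $\psi(z)$ on the joint spectral subspace where $\psi(1)\geq\psi'(1)$, and
\item with $\psi'(z)$ on the joint spectral subspace where $\psi(1)\leq\psi'(1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{Z-basic} there is a path $(\theta_r)_{r\in[0,1]}$ of unital homomorphisms $\cZ\to\cZ\otimes\cZ$ with $\theta_r(z)=z\otimes1$ for $r\leq1/2$ and $\theta_r(z)=1\otimes z$ for $r\geq2/3$. Sending $z$ to the function
\[
(s,s')\mapsto\max(s,s')\,\theta_{s'/(s+s')}(z),
\]
with value $0$ at the origin, defines an order zero map $\cZ\to\widetilde{C}\cZ\otimes\widetilde{C}\cZ$. This function equals $sz\otimes1$ where $s\geq s'$ and $1\otimes s'z$ where $s\leq s'/2$. Compose with the representation of $\widetilde{C}\cZ\otimes\widetilde{C}\cZ$ determined by $\psi$ and $\psi'$.
\end{proof}

\begin{lemma}\label{L-cones}
Let $C$ be a unital C$^*$-algebra and $m\in\Nb$. Suppose that for every $r\in\Nb$ there are $r$ pairwise commuting unital C$^*$-subalgebras of $C$ each of which has an $m$-full cone. Then for every $n\geq2$ there is a unital homomorphism $Z_{n,n+1}\to C$.
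\end{lemma}

\begin{proof}
Take $\varphi_0$ and $v_0$ in $Z_{n,n+1}$ satisfying the relations in \ref{Z-relations}. After reparametrizing the interval we may assume that they are constant on $[0,1/2]$. Their values there satisfy the relations in $M_n$. An order zero map $M_n\to M_n$ is a scalar multiple of an automorphism, so on this interval $v_0$ has rank at most one in $M_n$ while $v_0^*v_0$ is scalar. Thus $v_0=0$ and $\varphi_0$ is a unital homomorphism on $[0,1/2]$. Multiplying $\varphi_0(e_{11})$ by the function $(1-2t)_+$ we get a nonzero positive element $z_0$ with
\[
\varphi_0(e_{11})z_0=z_0,\qquad v_0^*z_0=0 .
\]
View $Z_{n,n+1}$ as a unital subalgebra of $\cZ$. By simplicity there are $c_1,\dots,c_{m'}\in\cZ$ with $\sum_lc_l^*z_0^2c_l=1$. Put $N=mm'$.

For large $r$ there are numbers $a(i,j)\in\{1,\dots,N\}$, $1\leq i<j\leq r$, such that
\begin{equation}\label{E-colouring}
\text{each $\alpha\in\{1,\dots,N\}^r$ satisfies $\alpha(i)=\alpha(j)=a(i,j)$ for some $i<j$.}
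\end{equation}
Indeed each $\alpha$ is constant on a set of size at least $r/N$. So if the $a(i,j)$ are chosen uniformly and independently then \eqref{E-colouring} fails with probability at most $N^r(1-1/N)^{(r/N)(r/N-1)/2}$, which tends to zero. Fix such an $r$, along with $m$-full cones $\psi_1,\dots,\psi_r$ in commuting subalgebras, and put $f_i=\psi_i(1)$. Multiplying the elements from Definition~\ref{D-cone} on the left by the elements $\psi_i(z_0c_l)$, we obtain $x_{i,1},\dots,x_{i,N}$ in the $i$th subalgebra such that
\begin{equation}\label{E-x}
\sum_ax_{i,a}^*x_{i,a}=1,\qquad f_ix_{i,a}=\psi_i(\varphi_0(e_{11}))x_{i,a}=x_{i,a},\qquad\psi_i(v_0^*)x_{i,a}=0 .
\end{equation}

Represent $C$ faithfully and unitally on a Hilbert space. Set $\Psi=\psi_1\vee(\psi_2\vee(\cdots\vee\psi_r))$ and $f=\Psi(1)=\max_if_i$. For $i<j$ let $Q_{ij}$ be the joint spectral subspace on which $f_i=f_j=1$ and $f_l\leq1/2$ for all $l\neq i,j$. These subspaces are pairwise orthogonal. Applying Lemma~\ref{L-join}(ii) to the first $i-1$ joins and Lemma~\ref{L-join}(i) to the $i$th, we see that $\Psi(z)$ agrees with $\psi_i(z)$ on $Q_{ij}$.

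Let $h(t)=[2-4t]$, and define
\[
y_{ij}=x_{i,a(i,j)}\,x_{j,a(i,j)}\,h(f),\qquad y=\sum_{i<j}y_{ij}.
\]
We have $f_iy_{ij}=f_jy_{ij}=y_{ij}$. For $l\neq i,j$ the element $(f_l-1/2)_+$ commutes with the first two factors of $y_{ij}$ and annihilates the third. So the range of $y_{ij}$ lies in $Q_{ij}$, and \eqref{E-x} gives
\begin{equation}\label{E-y}
fy=\Psi(\varphi_0(e_{11}))y=y,\qquad\Psi(v_0^*)y=0 .
\end{equation}
Write $b_{i,a}=x_{i,a}^*x_{i,a}$. The positive elements $\prod_lb_{l,\alpha(l)}$, for $\alpha\in\{1,\dots,N\}^r$, sum to $1$, and those with $\alpha(i)=\alpha(j)=a$ sum to $b_{i,a}b_{j,a}$. Hence by \eqref{E-colouring} and the orthogonality of the $Q_{ij}$,
\[
y^*y=h(f)\Big(\sum_{i<j}b_{i,a(i,j)}b_{j,a(i,j)}\Big)h(f)\geq h(f)^2 .
\]

Now let $g(t)=[4t]$ and $g_1=(1-h^2)^{1/2}$, so that $gg_1=g_1$. Put $\varphi_1=g(\Psi)\circ\varphi_0$ and $v_1=y+g_1(\Psi)(v_0)$. By \eqref{E-y} we have $\varphi_1(e_{11})v_1=v_1$, and the two summands of $v_1$ have orthogonal ranges. Consequently
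\[
v_1^*v_1\geq h(f)^2+g_1^2(\Psi)(1-\varphi_0(1))=1-g_1^2(\Psi)(\varphi_0(1))\geq1-\varphi_1(1).
\]
In particular $1-\varphi_1(1)$ is Cuntz subequivalent to $v_1^*v_1$, and so there is a $c\in C$ with $c^*v_1^*v_1c=2(1-\varphi_1(1)-1/2)_+=(1-2\varphi_1(1))_+$. With $g_2(t)=[2t]$, the map $\varphi=g_2(\varphi_1)$ and the element $v=v_1c$ satisfy the relations in \ref{Z-relations}.
\end{proof}

\section{Producing approximately invariant embeddings}\label{S-invariant}

\begin{theorem}\label{T-invariant}
Let $d\in\Nb$, $n\geq2$, $\cF\Subset Z_{n,n+1}$, and $\eps>0$. Then the following holds for all sufficiently large $L\in\Nb$. Let a group $G$ act on a set $I$, let $\Omega\Subset G$ be symmetric and contain the identity, and let $o\in I$ satisfy $|\Omega^Lo|\leq L^d$. Then there is a unital homomorphism $\Phi:Z_{n,n+1}\to\cZ^{\otimes\Omega^{L-1}o}\subseteq\cZ^{\otimes I}$ such that
\[
\|g\Phi(z)-\Phi(z)\|<\eps\qquad\text{for all } g\in\Omega\text{ and } z\in\cF .
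\]
\end{theorem}

\begin{proof}
Given such data, put $W=\Omega^Lo$ and define $w\in[0,1]^W$ by $w_t=1-|t|/L$, where $|t|$ is the least $j\geq0$ with $t\in\Omega^jo$. Then $w_o=1$ and $\supp w=\Omega^{L-1}o$. Let $\Sigma$ be the set of all $\sigma\in\fS_W$ with $\|\sigma w-w\|_\infty\leq1/L$. For $g\in\Omega$, extend the bijection $g:W\cap g^{-1}W\to gW\cap W$ to a permutation of $W$. This permutation agrees with $g$ on $\supp w$. It belongs to $\Sigma$, because $g$ changes $|t|$ by at most $1$ and $w$ vanishes both on $W\setminus g^{-1}W$ and on $W\setminus gW$. So it suffices to achieve approximate invariance under $\Sigma$.

Suppose that the theorem fails, and take counterexamples with associated data $L_i$, $o_i$, $W_i$, $w_i$, $\Sigma_i$, where $L_i\to\infty$. Let $\cC$ be the unital C$^*$-subalgebra of $\prod_\omega\cZ^{\otimes\supp w_i}$ given by the bounded sequences $(a_i)$ such that
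\[
\lim_{i\to\omega}\ \max_{\sigma\in\Sigma_i}\|\sigma a_i-a_i\|=0,
\]
the norm being that of $\cZ^{\otimes W_i}$. We will construct a unital homomorphism $Z_{n,n+1}\to\cC$. By semiprojectivity it lifts to unital homomorphisms $Z_{n,n+1}\to\cZ^{\otimes\supp w_i}$ for $\omega$-almost all $i$, which gives a contradiction.

For each $r$, an isomorphism $\cZ^{\otimes r}\cong\cZ$, applied at every site, yields $r$ unital endomorphisms of $\cC$ with commuting ranges. By Lemma~\ref{L-cones} and the comment after Definition~\ref{D-cone}, it is therefore enough to find an order zero map $\psi:\cZ\to\cC$ with $\psi(1)$ full.

Fix $i$ and drop it from the notation. For $b=2,3$ apply Lemma~\ref{L-tournament} to $W$ with $\delta=1/(2d)$ to get $\Lambda_b$, $f_{b,t}$, and $v_{b,l}$. We may use the same $K$ for both values of $b$, and it does not depend on $i$. Put $E_b=M_{\Lambda_b}\otimes\cZ$, regard $\cE_W(M_{\Lambda_b})$ as a subalgebra of $\cE_W(E_b)$, and define
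\[
\chi_b(z)=\sum_{t\in W}f_{b,t}\otimes z^{(t)},\qquad z\in\cZ .
\]
By (i) and (ii) of Lemma~\ref{L-tournament} this is an order zero map into the $\fS_W$-invariant part of $\cE_W(E_b)$. The difference $\chi_b(z)(s)-\chi_b(z)(s')$ is block diagonal over the configurations, and at most two sites contribute to each block. So $\chi_b(z)$ is $2\|z\|KL^{1/2}$-Lipschitz.

The numbers $p=|\Lambda_2|$ and $q=|\Lambda_3|$ are coprime, and hence $Z_{p,q}\otimes\cZ\otimes\cZ$ embeds unitally into $\cZ$. The two cones in $Z_{p,q}$, each tensored with its own copy of $\cZ$, give unital homomorphisms $\rho_b:\widetilde{C}E_b\to\cZ$ with commuting ranges such that
\begin{equation}\label{E-sum}
\rho_2(\iota)+\rho_3(\iota)=1,
\end{equation}
where $\iota(s)=s1$. For $a\in\cE_W(E_b)$ let $a_w(s)=a(ws)$, the product $ws$ being taken coordinatewise. Then $a\mapsto a_w$ is a unital homomorphism into $\cE_{\supp w}(E_b)$, and so the formula $\Delta_b(a)=\rho_b^{\otimes W}(a_w)$ defines unital homomorphisms $\Delta_2$ and $\Delta_3$ into $\cZ^{\otimes\supp w}$ with commuting ranges. If $a$ is $\fS_W$-invariant and $\ell$-Lipschitz then $\sigma(a_w)=a_{\sigma w}$, and hence
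\begin{equation}\label{E-invariance}
\|\sigma\Delta_b(a)-\Delta_b(a)\|\leq\ell/L\qquad\text{for all }\sigma\in\Sigma .
\end{equation}
Let $\eta(t)=[4t-1]$. Since $w_o=1$, Lemma~\ref{L-tournament}(iv) and \eqref{E-sum} give
\begin{equation}\label{E-full}
\sum_{b=2,3}\sum_{l=1}^K\Delta_b(v_{b,l})^*\Delta_b(\chi_b(1))\Delta_b(v_{b,l})\geq\sum_{b=2,3}\eta(\rho_b(\iota))^{(o)}\geq1 .
\end{equation}

Now let $i$ vary. As $L_i^{1/2}/L_i\to0$, \eqref{E-invariance} shows that the elements $\Delta_b(v_{b,l})$ define elements of $\cC$ and that the maps $\Delta_b\circ\chi_b$ define order zero maps $\psi_2,\psi_3:\cZ\to\cC$. Their ranges commute, and $\psi_2(1)+\psi_3(1)$ is full in $\cC$ by \eqref{E-full}. So we can take $\psi=\psi_2\vee\psi_3$.
\end{proof}

\section{Nonamenable rigid stabilizers}\label{S-rigid}

Large finite alternating groups supply matrix algebras of large size away from their trivial representation. As in \cite{KerPet26}, the difficulty is to move the trivial representation. Here we do this with a bounded number of finite groups that together generate a nonamenable group.

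\begin{lemma}\label{L-rigid}
Let $\Gamma$ be a finitely generated group of polynomial growth and $\Gamma\curvearrowright X$ a free minimal action on the Cantor set. Suppose that $\fF(\Gamma,X)_U$ is nonamenable for every nonempty open set $U$. Then $\cZ$ embeds unitally into $C^*_\lambda(\fA(\Gamma,X)_U)_\omega$ for every nonempty open set $U$.
\end{lemma}

\begin{proof}
Abbreviate the two groups to $\fF$ and $\fA$. Let $\Gamma_R$ be the ball of radius $R$ for a word length on $\Gamma$, and give each orbit the corresponding metric. By polynomial growth there is an $m\geq3$ such that $|\Gamma_{7R}|\leq m|\Gamma_R|$ for arbitrarily large $R$. We will show that $C^*_\lambda(\fA_U)_\omega$ has an $m$-full cone for every nonempty open $U$. Since $U$ contains arbitrarily many disjoint nonempty open sets, whose rigid stabilizers commute, Lemma~\ref{L-cones} and \ref{Z-diagonal} will then finish the proof.

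By minimality $U$ contains a clopen tower with $m$ nonempty levels. So there are a nonempty clopen set $V\subseteq U$ and $g_1,\dots,g_m\in\fA_U$ such that the sets $g_aV$ are pairwise disjoint. The $3$-cycles supported in $V$ generate a nontrivial normal subgroup $N$ of $\fF_V$. Choose $g\in N$ and a nonempty open $V'\subseteq V$ with $gV'\cap V'=\emptyset$. For $h,h'\in\fF_{V'}$ the commutator of $h$ and $h'$ equals that of $hgh^{-1}g^{-1}$ and $h'$, and so it lies in $N$. Thus $N$ contains the commutator subgroup of $\fF_{V'}$ and is nonamenable. Fix finitely many $3$-cycles supported in $V$ that generate a nonamenable group.

Let $n\geq6$. Take an $R$ as above which is so large that the orbits of each of these $3$-cycles have diameter at most $R$ and every ball $\Gamma_Rx$ contains at least $n$ points of $V$. The latter is possible by minimality and compactness. Because the action is free, the greedy algorithm, run over a fine clopen partition, produces a clopen set $Y$ such that $\Gamma_{2R}Y=X$ and the balls $\Gamma_Ry$ for $y\in Y$ are pairwise disjoint. Each ball $\Gamma_{6R}y$ then contains at most $m$ points of $Y$. A greedy colouring therefore splits $Y$ into clopen sets $Y_1,\dots,Y_m$ such that each $(\Gamma_{3R},Y_a)$ is a tower. Every subset of an orbit with diameter at most $R$ lies in a column of one of these towers.

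By partitioning their bases, we write each of our $3$-cycles as a product of pieces, where each piece is a $3$-cycle all of whose nontrivial orbits lie in columns of one of the towers. Partition each $Y_a$ into nonempty clopen sets $B$ so small that, for each $s\in\Gamma_{3R}$, the level $sB$ is contained in or disjoint from $V$ and every piece acts on $sB$ as a single element of $\Gamma$. Put $S_B=\{s\in\Gamma_{3R} : sB\subseteq V\}$ and
\[
H_a=\prod_{B\subseteq Y_a}\fA(S_B,B)\subseteq\fA_V .
\]
Every piece belongs to some $H_a$, and so the finite groups $H_1,\dots,H_m$ generate a nonamenable group. For a finite group $H$ write $p_H=|H|^{-1}\sum_{h\in H}u_h$. The regular representation of a nonamenable group has no almost invariant vectors, and hence $\sum_a(1-p_{H_a})$ is invertible in $C^*_\lambda(\fA_U)$.

The groups $g_aH_ag_a^{-1}$ have disjoint supports. Let $H$ be their product and put $q_n=1-p_H$. Then $u_{g_a}^*q_nu_{g_a}\geq1-p_{H_a}$, and so $c=\sum_au_{g_a}^*q_nu_{g_a}$ is invertible. The elements $x_{a,n}=q_nu_{g_a}c^{-1/2}$ satisfy
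\[
q_nx_{a,n}=x_{a,n},\qquad\sum_{a=1}^mx_{a,n}^*x_{a,n}=1 .
\]
As $H$ is a product of alternating groups of degree at least $n$, the algebra $D_n=q_n\Cb H$ is a direct sum of matrix algebras of size at least $n-1$. Every sufficiently large integer is a nonnegative integer combination of $j$ and $j+1$, so for each $j$ there is a unital homomorphism $Z_{j,j+1}\to D_n$ once $n$ is large. By \ref{Z-diagonal} there is a unital homomorphism $\cZ\to\prod_\omega D_n$. As a map into $C^*_\lambda(\fA_U)_\omega$ it is an $m$-full cone, as witnessed by the sequences $(x_{a,n})_n$.
\end{proof}

\section{Proofs of Theorems~\ref{T-full}, \ref{T-homeo}, and \ref{T-Bernoulli}}\label{S-proofs}

\begin{proof}[Proof of Theorem~\ref{T-homeo}]
The assertion about $F_2$ in (ii) follows from \ref{Z-free}. Let $\Omega\Subset G$ be symmetric and contain the identity, and let $n\geq2$, $\cF\Subset Z_{n,n+1}$, and $\eps>0$. Take $d$ as in (i). Choose an $L$ which is large enough for Theorem~\ref{T-invariant} and for which there is a nonempty open set $O$ with $|\Omega^Lx|\leq L^d$ for all $x\in O$. Let $o\in O$ maximize $|\Omega^Lo|$, and put $W=\Omega^Lo$.

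Take an open set $U$ with $o\in U\subseteq O$ such that $hU\cap h'U=\emptyset$ whenever $h,h'\in\Omega^L$ and $ho\neq h'o$. If $h,h'\in\Omega^L$ and $ho=h'o$, then $h$ and $h'$ agree on $U$, since a point $x\in U$ with $hx\neq h'x$ would have $|\Omega^Lx|>|W|$. In that case conjugation by $h$ and conjugation by $h'$ agree on $G_U$.

Let $\theta:\cZ\to C^*_\lambda(G_U)_\omega$ be a unital embedding. For $t=ho$ with $h\in\Omega^L$, the map $\theta_t=\Ad(u_h)\circ\theta$ depends only on $t$, and its range lies in $C^*_\lambda(G_{hU})_\omega$. The ranges for different $t$ commute. Since $\cZ$ is nuclear, the $\theta_t$ combine to give a unital homomorphism $\theta_W:\cZ^{\otimes W}\to C^*_\lambda(G)_\omega$. For $g\in\Omega$ and $t\in\Omega^{L-1}o$ we have $\Ad(u_g)\circ\theta_t=\theta_{gt}$. Thus, with $\Phi$ as given by Theorem~\ref{T-invariant},
\[
\|u_g\theta_W(\Phi(z))u_g^*-\theta_W(\Phi(z))\|\leq\|g\Phi(z)-\Phi(z)\|<\eps
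\]
for all $g\in\Omega$ and $z\in\cF$. Now apply \ref{Z-diagonal} and \ref{Z-central}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-full}]
Given $\Omega\Subset G$, there is an $S\Subset\Gamma$ such that $\Omega x\subseteq Sx$ for all $x\in X$. Then $|\Omega^Lx|\leq|S^L|$, which grows at most polynomially in $L$. So condition (i) of Theorem~\ref{T-homeo} holds. Since $G_U$ contains $\fA(\Gamma,X)_U$, condition (ii) holds by \ref{Z-free} in the first case and by Lemma~\ref{L-rigid} in the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-Bernoulli}]
Fix a finite symmetric generating set $\Omega$ containing the identity and a point $o_0\in I$. There is a $d\in\Nb$ such that $|\Omega^{3L}o_0|\leq L^d$ for all large $L$. Let $o$ be a point at distance $2L$ from $o_0$ in the Schreier graph. For large $L$ the set $\Omega^Lo$ has at most $L^d$ elements and misses any prescribed $J\Subset I$. Theorem~\ref{T-invariant} thus gives unital homomorphisms $Z_{n,n+1}\to\cZ^{\otimes I}\subseteq B^{\otimes I}$ which commute with $B^{\otimes J}$ and are as close to $\Omega$-invariant as we wish on any given finite set. Apply \ref{Z-diagonal} and \ref{Z-central} with $A=B^{\otimes I}$ and $D$ either of the crossed products. For the last assertion take $B=C^*_\lambda(H)$ and use \ref{Z-free}.
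\end{proof}

\begin{remark}\label{R-example}
The following variation on a group of Vaes \cite{Vae12} shows that $\cZ$-stability of a simple reduced group C$^*$-algebra does not follow from strict comparison and the McDuff property. Let $\Lambda_k=\bigoplus_{i\geq k}\fS_3$ for $k\geq0$. Let $H$ be generated by $\Lambda_0$ and elements $t_1,t_2,\dots$, subject to the relations that $t_k$ centralizes $\Lambda_k$, and put $G=H*_{\Lambda_0}(\Lambda_0\times F_2)$. This is a graph product. The subgroup generated by $F_2$, the elements $t_1,\dots,t_k$, and the summands of $\Lambda_0$ with $i<k$ is a nonelementary free product with $\langle t_k\rangle$ as one factor. So $C^*_\lambda(G)$ is selfless by \cite[Theorem~1]{Oza25} and \cite[Theorem~4.1]{Rob25}, and in particular it is simple and has strict comparison. The summands of $\Lambda_0$ provide noncommuting central sequences, and so the von Neumann algebra of $G$ is McDuff.

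Since $\Lambda_0$ is amenable, $C^*_\lambda(G)$ acts on $\ell^2(G/\Lambda_0)$. Let $\xi$ be the basis vector at the trivial coset. The group $F_2$ acts on $G/\Lambda_0$ by conjugation, and $h\in F_2$ then sends $a\xi$ to $u_hau_h^*\xi$. The stabilizer of a nontrivial coset $g\Lambda_0$ is cyclic if $g\in\Lambda_0\times F_2$. For other $g$ it fixes an edge of the Bass--Serre tree, and so it is torsion and hence trivial. Thus $F_2$ has no almost invariant vectors orthogonal to $\xi$. It follows that $\|a_i\xi-\langle a_i\xi,\xi\rangle\xi\|\to0$ along $\omega$ for every central sequence $(a_i)$. So $C^*_\lambda(G)_\omega\cap C^*_\lambda(G)'$ has a character, and $C^*_\lambda(G)$ is not $\cZ$-stable.
\end{remark}

\end{document}
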